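\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Lie}{\mathsf{L}}
\newcommand{\Fr}{\mathrm{Fr}}
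\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\title{On degeneracy loci of graded Poisson structures.\\
Bondal's conjecture for projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By studying formal symmetries along a minimal Poisson subvariety, we
bound from below the dimensions of the degeneracy loci of a graded
Poisson structure. We deduce Bondal's conjecture for projective spaces:
for every Poisson structure on $\PP^N$ and every $k$ with $0\le 2k<N$,
the locus where the rank is at most $2k$ has dimension at least $2k+1$.
\end{abstract}

\section*{Introduction}

Let $\pi$ be a holomorphic Poisson structure on a complex manifold $X$,
and let $D_{2k}(\pi)$ be the locus where its rank is at most $2k$. For an
arbitrary bivector field the expected codimension of this locus is
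$\binom{\dim X-2k}{2}$, so that one would expect it to be empty for
small $k$. In his study of non-commutative projective spaces, Bondal
\cite{Bon} conjectured that if $X$ is Fano and $2k<\dim X$, then
$D_{2k}(\pi)$ has a component of dimension at least $2k+1$.

Polishchuk \cite{Po} used Bott's vanishing theorem to treat the locus
where the rank first drops (see also \cite{Be}). The submaximal locus
was treated by Gualtieri and Pym \cite{GP} in even dimension, and by
Druel, Pereira, Pym and Touzet \cite{DPPT} in odd dimension. Together
these results give the conjecture for $\dim X\le5$. See also \cite{Aza}
for a statement on pairs of consecutive loci. To our knowledge, the
conjecture was open on $\PP^N$ for each $N\ge6$.

We prove it for all Poisson structures on $\PP^N$, for all $N$ and all
$k$ (Theorem~\ref{th:bondal}). We do not settle it for arbitrary Fano
manifolds. The result comes from a statement on graded rings, which is
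better suited to induction. Consider a Poisson structure of degree zero
on $\C[[y]][x]$, where the variables $y$ have degree zero and the
variables $x$ have positive degrees. Our main result
(Theorem~\ref{th:main}) says that if $D_{2j}$ contains $\{x=0\}$ and is
not the whole space, then $\dim D_{2j}\ge 2j$.

Here is the plan of the proof. Suppose that $\dim D_{2j}<2j$.
\begin{itemize}
\item[(i)] We choose a minimal invariant subvariety $Y$ not contained in
$D_{2j}$. The Poisson structure is formally homogeneous along
$Y\setminus D_{2j}$. The projectivization of this set receives a
projective manifold $W$ whose dimension exceeds the codimension of the
symplectic foliation. The leaves need not be algebraic.
\item[(ii)] Using vanishing theorems on $W$, we find a transitive Lie
algebra of formal symmetries whose elements are rational vector fields,
up to Hamiltonian fields with poles. We construct a central extension of
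this Lie algebra.
\item[(iii)] The extension yields a relation $\theta\cup h=0$, where $h$
is the polarization of $W$ and $\theta\in H^1(W;\C)$ is the monodromy of
a moment map. By Hodge theory $\theta=0$, and the moment map is a
rational function.
\item[(iv)] Its Hamiltonian vector field provides a second grading, which
lets us decrease the number of variables of positive degree.
\end{itemize}

The use of Bott's theorem and of the modular vector field in this
problem is due to \cite{Po,GP}. The closest precedent for (iii) is
\cite{DPPT}, where Hodge theory excludes Poisson subvarieties of corank
at most one with small boundary. The relation in (iii) is a formal
version of the Duistermaat--Heckman formula \cite{DH}.

\section{Review on graded Poisson structures}

This section fixes notation. General references are \cite{Po,We}.

Let $S=\C[[y_1,\dots,y_\sigma]][x_1,\dots,x_n]$, with $\deg y_i=0$ and
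$\deg x_i=d_i$ a positive integer. Set $M=\Spec S$, $\Sigma=\{x=0\}$ and
$E=\sum d_ix_i\partial_{x_i}$. Vector fields are combinations of the
$\partial_{y_i}$ and $\partial_{x_i}$. A tensor $T$ has degree $m$ if
$\Lie_ET=mT$. A \emph{graded Poisson structure} is a Poisson bivector
field $\Pi$ of degree zero on $M$. Its degeneracy locus $D_{2j}$ is the
zero set of $\Pi^{j+1}$.

We write $H_f=\{f,\cdot\}$, and call $f$ a Casimir if $H_f=0$.
Divergences are taken with respect to $dy\wedge dx$. The modular vector
field $Z$ is given by $Zf=\dv H_f$. It has degree zero and is a Poisson
vector field, that is, it preserves $\Pi$. For any Poisson vector field
$a$ one has
\begin{equation}\label{eq:basic}
[a,H_f]=H_{af},\qquad [Z,a]=H_{\dv a}.
\end{equation}

A closed subset is \emph{invariant} if it is defined by a homogeneous
ideal stable under $Z$ and all the $H_f$. The minimal primes of such an
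ideal are again stable \cite{Se}. The singular locus of an invariant
variety is invariant, being defined by a Fitting ideal of the module of
differentials. The sets $D_{2j}$ are invariant.

Let $2r>0$ be the generic rank of $\Pi$, and let $\delta\in S$ be a
homogeneous greatest common divisor of the coefficients of $\Pi^r$.

\begin{lemma}\label{le:delta}
The following hold in $S$ and in its completions at closed points.
\begin{enumerate}
\item Poisson vector fields and Poisson automorphisms preserve the ideal
$(\delta)$.
\item If $a,b$ are Poisson vector fields and
$a\wedge\Pi^r=b\wedge\Pi^r=0$, then $[a,b]=H_f$ for a function $f$ such
that $\delta f$ is regular. If $a,b$ have degree zero, so has $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of $\Pi^r/\delta$ have no common factor, and this
remains true after completion. This gives (a). In (b), we may write
$a=\Pi(\alpha,\cdot)$ and $b=\Pi(\beta,\cdot)$ over the fraction field.
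These fields are tangent to the leaves and preserve their symplectic
form, so $[a,b]=H_f$ for $f=\pm\Pi(\alpha,\beta)$. Finally,
$r\,a\wedge b\wedge\Pi^{r-1}=\pm f\,\Pi^r$.
\end{proof}

\section{Minimal invariant subvarieties}\label{se:minimal}

From here to the end of Section~\ref{se:moment} we fix $j$, write
$D=D_{2j}$, and assume that
\begin{equation}\label{eq:bad}
\Sigma\subset D\ne M,\qquad \dim D<2j.
\end{equation}
Our first task is to move to a general point of $\Sigma$.

\begin{lemma}\label{le:general}
After replacing $\Pi$ by another graded Poisson structure on $M$
satisfying \eqref{eq:bad}, we may assume the following.
\begin{enumerate}
\item There are derivations $\partial'_1,\dots,\partial'_\sigma$ of the
field $\C$ such that the operators $\nabla_i=\partial_{y_i}-\partial'_i$
kill the coefficients of $\Pi$. Here $\partial'_i$ acts on $S$
coefficientwise.
\item There is an irreducible invariant subvariety $Y\not\subset D$ such
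that $Y\setminus D$ has no proper non-empty closed invariant subset.
\item The variety $Y\cap\Sigma$ is regular, and $Y\setminus D$ is smooth
over it. The fiber $Y_0$ of $Y$ at $y=0$ is irreducible, and $Y_0\cap D$
has codimension greater than $\dim Y-2j$ in $Y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a prime $\fq\subset\C[[y]]$, identify with $\C$ the algebraic closure
of its residue field $\kappa(\fq)$, as an abstract field. The formula
$$
\iota_\fq(f)=\sum_\alpha(\partial^\alpha f\bmod\fq)\,y^\alpha/\alpha!
$$
defines a ring endomorphism of $\C[[y]]$ commuting with the
$\partial_{y_i}$. Call a ring endomorphism $\iota$ \emph{generic} if it
commutes with the $\partial_{y_i}$ and sends non-zero elements to units.
Then $\iota_{(0)}$ is generic, and so is $\iota_\fq\circ\iota$ whenever
$\iota$ is.

Applying a generic $\iota$ to the coefficients of $\Pi$ gives a graded
Poisson structure $\iota\Pi$. It satisfies \eqref{eq:bad}, since $\iota$
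factors through the fraction field and is therefore flat. It also
satisfies (a). Indeed, $f\mapsto(\iota f)(0)$ embeds the fraction field
in $\C$, and we take for $\partial'_i$ any extension of the derivation
that corresponds to $\partial_{y_i}$.

Among all generic $\iota$ and all irreducible $Y\not\subset
D_{2j}(\iota\Pi)$ invariant for $\iota\Pi$, choose a pair with $\dim Y$
minimal. Then (b) holds, and in particular $Y\setminus D$ is regular.
Let $\fq$ be the ideal of $Y\cap\Sigma$, and $Y_\eta$ the fiber of $Y$
over $\fq$. By the Jacobian criterion \cite[Theorem 30.10]{Mat}, the ring
$R=\C[[y]]/(\iota_\fq\fq)$ is regular of dimension $\dim(Y\cap\Sigma)$.
By Hensel's lemma it has a coefficient field that is an algebraic
closure of $\kappa(\fq)$. The inverse image of $Y$ under $\iota_\fq$ is
$Y_\eta\times_{\kappa(\fq)}\Spec R$. Each of its components is thus the
product of $\Spec R$ with a geometric component of $Y_\eta$. Such a
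component is invariant for $\iota_\fq\iota\Pi$, has the same dimension as
$Y$, and satisfies (c). It satisfies (b) by minimality of the dimension.
\end{proof}

We denote by $\fp$ the ideal of $Y$, and set
$$
U=[(Y\setminus D)/\C^\times],\qquad w=\dim Y-2j.
$$
The stack $U$ has finite stabilizers. Statements on $U$ may be read as
equivariant statements on $Y\setminus D$. Since $\Pi$ is tangent to $Y$
and has rank at least $2j+2$ outside $D$, we have $w\ge2$.

Cut $Y_0$ by $\dim Y_0-w-1$ general homogeneous polynomials $f_l$ of
degree $d=d_1\cdots d_n$. The intersection meets $D$ only at the origin,
and is smooth elsewhere. Remove the origin and let $\widehat W$ be a
connected component. Pull $\widehat W$ back by $x_i=u_i^{d_i}$,
projectivize, and resolve the singularities of one component. We obtain
a projective manifold $W$ of dimension $w$, mapping onto
$\widehat W/\C^\times$, and a globally generated big line bundle $L$ on
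$W$. Functions of degree $m$ on $\widehat W$ give sections of $L^m$. Set
$h=c_1(L)$. We shall freely replace $W$ by connected finite \'etale
covers.

By the Kawamata--Viehweg theorem, since $w\ge 2$,
\begin{equation}\label{eq:KV}
H^0(W;\mathcal E\otimes L^{-i})=H^1(W;\mathcal E\otimes L^{-i})=0
\qquad(i>0)
\end{equation}
for any iterated extension $\mathcal E$ of numerically trivial line
bundles.

Each prime factor of $\delta$ defines an invariant hypersurface. Like
any homogeneous hypersurface it meets $\widehat W$, and hence it contains
$Y$. Therefore
\begin{equation}\label{eq:regular}
\text{an element of $S[1/\delta]$ regular at one point of $\widehat W$
belongs to $S$.}
\end{equation}

\section{Formal frames}

We use the formal geometry of Gelfand and Kazhdan \cite{GK}.
Lemma~\ref{le:reduction} is in the spirit of Gromov's open-dense orbit
theorem \cite{Gr} and of Malgrange's Galois groupoid \cite{Mal}.

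For $v\in\widehat W$, let $\cO_v(m)$ be the space of formal functions of
degree $m$ on $M$ at $v$, and let
$\cO_v=\bigoplus_{m\in\mathbb Z}\cO_v(m)$. Fix $v_0\in\widehat W$ and a
point of $W$ above it, and write $\cO=\cO_{v_0}$. Let $I\subset\cO$ be
the ideal of $Y$, and $\fm$ the maximal ideal of $\cO(0)$. One has
$\cO=\cO(0)[t^{\pm1}]$ for any invertible $t\in\cO(1)$, for instance a
root of a coordinate.

Spaces of formal tensors of fixed degree and bounded pole order are
linearly compact. All linear maps between them will be continuous. Such
a map has closed image, is open onto its image, and splits over its
image.

A \emph{frame} at $v$ is a graded isomorphism $e\colon\cO_v\to\cO$ that
respects the ideals of $Y$. Frames form a principal bundle $\Fr\to U$
under a pro-algebraic group, the projective limit of the bundles of
finite jets of frames. Let $e_0$ be the identity frame at $v_0$. The
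canonical form $\omega$ identifies $T_e\Fr$ with the space of degree zero
derivations of $\cO$ that preserve $I$. For any homogeneous tensor field
$T$ on $M$, one has
\begin{equation}\label{eq:MC}
d(eT)=\Lie_\omega(eT),\qquad d\omega(u,u')=[\omega(u),\omega(u')].
\end{equation}

We call \emph{elementary} the vector fields $Z$ and $H_{\log f}$, where
$f$ is an invertible homogeneous function defined \'etale locally. They
have degree zero, and locally generate the same module as $Z$ and the
Hamiltonian fields. An elementary field $a$ lifts canonically to $\Fr$.
On this lift $\omega$ takes the value $e(a)$, and the derivative of $eT$
along it is $e(\Lie_aT)$. A closed principal subbundle $P\subset\Fr$ is
\emph{admissible} if it contains $e_0$ and all these lifts are tangent to
it.

\begin{lemma}\label{le:reduction}
Let $P$ be admissible, with structure group $G$.
\begin{enumerate}
\item A non-empty closed subscheme of $P$ stable under $G$ and under the
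lifted elementary fields is equal to $P$.
\item Let $\Phi$ be an equivariant morphism from $P$ to a countable
projective limit of $G$-varieties. If $\Phi$ is killed by the lifted
elementary fields, then its fiber through $e_0$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the subscheme comes from a closed subscheme of $U$ with
invariant support. We apply Lemma~\ref{le:general}(b) and the fact that
$U$ is reduced.

In (b), suppose first that the target is a variety, and let $O$ be the
orbit of $\Phi(e_0)$. By (a), $\Phi^{-1}(\overline O)=P$ and
$\Phi^{-1}(\overline O\setminus O)=\emptyset$. So $\Phi$ takes its values
in $O$, and the fiber is a principal bundle under the stabilizer. In
general we get a decreasing sequence of principal subbundles. Their
images in a bundle of finite jets stabilize, because their structure
groups do. The stable images form a surjective system of principal
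bundles, whose limit is the fiber of $\Phi$.
\end{proof}

The operator $\nabla_i$ induces an $S$-linear map
$\overline\nabla_i\colon\fp\to S/\fp$, that is, a normal vector field
along $Y$. It is preserved by the elementary fields, because
$[\nabla_i,H_f]=H_{\nabla_if}$ is tangent to $Y$ and $[\nabla_i,Z]=0$.
Hence the equations
\begin{equation}\label{eq:P1}
e(\Pi)=\Pi,\qquad e(\overline\nabla_i)=\overline\nabla_i
\end{equation}
define an admissible bundle $P$. We shall shrink it three times in
Section~\ref{se:symmetries}, keeping the same notation. Everything before
that section applies to each of these bundles.

In each case $\fg=\omega(T_eP)$ is the Lie algebra defined by the
linearized equations, and does not depend on $e$. Let $G$ be the
structure group of $P$ and $\fg_0$ its Lie algebra. Then $\fg/\fg_0$ is
the tangent space to $U$. Set
$$
\cK_N=\delta^{-N}\cO(N\deg\delta),\qquad
\fh=H(\cK_0),\qquad \fh_0=\fh\cap\fg_0 .
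$$
By Lemmas~\ref{le:delta}(a) and~\ref{le:reduction}(a), the frames in $P$
respect the ideal $(\delta)$, and hence the spaces $\cK_N$. The space
$\fh$ is an ideal of $\fg$. Its image in $\fg/\fg_0$ is the tangent space
to the symplectic leaf of $U$, which has dimension at least $2j$. Thus
\begin{equation}\label{eq:q}
q:=\dim\fg/(\fg_0+\fh)<w.
\end{equation}

After a finite \'etale cover of $W$, the component $P_W$ through $e_0$ of
the pull-back of $P$ is a principal bundle under the identity component
$G^\circ$. Write $G^\circ$ as the semidirect product of a reductive group
and a pro-unipotent group. Let $K$ be a maximal compact subgroup of the
former, $\fk$ its Lie algebra, and $\fz$ the center of $\fk_\C$. Choose a
$C^\infty$ reduction $P_K$ of $P_W$ to $K$.

A character $\chi$ of $\fg_0$, or of $\fk$, has a Chern--Weil class
$c(\chi)\in H^2(W;\C)$. If $\chi$ extends to a character of $\fg$, then
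$\chi(\omega)$ is closed and $c(\chi)=0$. We denote by $\chi_0$ the
character of $\fg_0$ on $\cO(1)/\fm\cO(1)$, so that $c(\chi_0)=h$.

The next lemma is Bott's vanishing theorem \cite{Bott} in our setting.

\begin{lemma}\label{le:bott}
The characteristic class of a $G^\circ$-invariant homogeneous polynomial
of degree $w$ on $\fg_0/\fh_0$ is zero.
\end{lemma}

\begin{proof}
Extend the Lie algebra morphism $\fg_0+\fh\to\fg_0/\fh_0$ to a
$K$-equivariant linear map $\varphi$ on $\fg$. Then $\varphi(\omega)$ is
a connection form on $P_K$. By \eqref{eq:MC}, its curvature lies in the
ideal generated by the $q$ components of $\omega$ modulo $\fg_0+\fh$. The
$w$-th power of this ideal is zero by \eqref{eq:q}.
\end{proof}

\begin{lemma}\label{le:flat}
Let $F\colon P_W\to\cO(0)/I$ be an equivariant $C^\infty$ map with
$dF=\omega F$. Then $F(e)=e(f)$ for some $f\in\C[[y]]$.
\end{lemma}

\begin{proof}
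The map $F$ is holomorphic, since $\omega$ has type $(1,0)$. Suppose
that it vanishes to order at least $l$ everywhere. Its term of order $l$
is a section of $\mathrm{Sym}^lT^*U$ on $W$. By the equation, it is a
section of $\mathrm{Sym}^l\mathcal N$, where $\mathcal N$ is the
pull-back of the conormal bundle of $\widehat W$ in $Y$. By
Lemma~\ref{le:general}(c), $\mathcal N$ is the sum of a trivial bundle
spanned by coordinates on $Y\cap\Sigma$ and of copies of $L^{-d}$ spanned
by the $df_l$. Hence this term is a polynomial in $y$ with constant
coefficients. We subtract it and proceed by induction on $l$.
\end{proof}

\section{Rationality of formal tensors}

We call a formal tensor \emph{rational} if its coefficients belong to
$S[1/\delta]$. This section gives two criteria for rationality. They are
related to the finiteness theorems for formal functions in \cite{Ha}.

At $v\in\widehat W$ we use the coordinates $y$ and $\xi=x-v$. Put
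$|\beta|=\sum d_i\beta_i$, and consider on $W$ the sheaves
$$
\cJ(m)=\prod_{\alpha,\beta}L^{m-|\beta|}\,y^\alpha\xi^\beta
\ \supset\
\cJ'(m)=\prod_{\alpha,\ |\beta|\le m}L^{m-|\beta|}\,y^\alpha\xi^\beta .
$$
If $e$ is a local holomorphic section of $P_W$ and $f\in\cO(m)$, the
Taylor expansion of $e^{-1}f$ is a section of $\cJ(m)$. A general section
of $\cJ(m)$ is a family of formal functions that need not be homogeneous.
The field $E$ acts on such families $\cO_W$-linearly, and preserves
$\cJ'(m)$. Tensors with poles are expanded componentwise, after
multiplication by a power of $\delta$. A tensor is rational if its Taylor
coefficients vanish for $|\beta|$ large. We abbreviate
$$
\cJ_N=\delta^{-N}\cJ(N\deg\delta),\qquad
\cJ'_N=\delta^{-N}\cJ'(N\deg\delta).
$$
The sheaf $\cJ'_N$ contains the functions of degree zero in
$\delta^{-N}S$. The quotient $\cJ_N/\cJ'_N$ is a product of negative
powers of $L$, so
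\begin{equation}\label{eq:glue}
H^0(W;\cJ_N/\cJ'_N)=0 .
\end{equation}

\begin{proposition}\label{pr:invariants}
Let $T$ be a homogeneous formal tensor at $v_0$, with poles along
$\delta$. If $T$ is killed by $\fh$, then $e^{-1}T$ is rational for all
$e\in P_W$.
\end{proposition}

\begin{proof}
Let $V$ be the space of tensors killed by $\fh$ that have the same type,
degree and pole bound as $T$. Filter $V$ by the order of vanishing of the
numerator. Each graded piece $V_l$ is a finite dimensional
$G^\circ$-module killed by $\fh_0$. Its associated bundle $\cV_l$ is a
subbundle of a sum of line bundles $L^a$ with $a\le m$, where $m\ge0$
does not depend on $l$. Each Taylor coefficient factors through a
quotient of $V$ by a step of the filtration. So it is enough to bound,
independently of $l$, the integers $i>0$ for which there is a non-zero
map $\varphi\colon\cV_l\to L^{-i}$.

Choose an orbit closure of $G^\circ$ in the space of lines of $V_l$, such
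that $\varphi$ induces a non-zero section of
$\cO_{\mathcal X}(1)\otimes L^{-i}$ on the associated fiber bundle
$\mathcal X\to W$. The dimension $p$ of $\mathcal X$ is bounded
independently of $l$, since $G^\circ$ acts on the lines of $V_l$ through
its action on $\cO/\fm^2\cO$. Put $\zeta=c_1(\cO_{\mathcal X}(1))$ and
$\eta=\zeta+mh$. The classes $\eta$ and $h$ are nef, and $\eta-(i+m)h$ is
effective. Hence the intersection numbers $a_k=\eta^{p-k}h^k$ satisfy
$$
0\le a_k\le a_0/(i+m)^k .
$$
As $a_w>0$, we have $a_0>0$.

The integral of $\zeta^p$ along the fibers is a characteristic class in
$H^{2w}(W;\C)$ for the image of $G^\circ$ in $GL(V_l)$. It vanishes by
Lemma~\ref{le:bott}. Therefore
$$
0=(\eta-mh)^p\ \ge\ a_0\Bigl(2-\bigl(1+\tfrac{m}{i+m}\bigr)^p\Bigr),
$$
which bounds $i$.
\end{proof}

In the next statement, $\Lambda$ is either the map $f\mapsto H_f$ from
$\cK_1$ to vector fields of degree zero with a simple pole along
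$\delta$, or the inclusion $\cK_0\subset\cK_2$. We denote its source by
$\cK_N$.

\begin{proposition}\label{pr:lifting}
Let $V$ be a closed $G^\circ$-stable subspace of the target of $\Lambda$.
Assume that the irreducible subquotients of $Q=V/(V\cap\Lambda\cK_N)$ are
characters $\chi$ with $c(\chi)=0$. Then each element of $V$ can be
written
$$
A+\Lambda(f+c\log t),
$$
where $A$ is rational of degree zero, $f,c\in\cK_N$ and $\Lambda c=0$.
\end{proposition}

\begin{proof}
Let $\cV\to\cQ$ be the associated map of pro-bundles. A linear splitting
of $V\to Q$ and local sections of $P_W$ give local splittings
$\lambda_\alpha$ on a finite open covering of $W$. Write
$\lambda_\alpha-\lambda_\beta=\Lambda f_{\alpha\beta}$, where
$f_{\alpha\beta}\colon\cQ\to\cJ_N$ and $Ef_{\alpha\beta}=0$. By
Proposition~\ref{pr:invariants}, the kernel of $\Lambda$ in degree zero
lies in $\cJ'_N$. So $f_{\alpha\beta}$ is a cocycle modulo $\cJ'_N$.

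Since $\Lambda$ is equivariant and open onto its image, each Taylor
coefficient of this cocycle factors through a quotient of $\cQ$ of finite
rank. Such a quotient is an iterated extension of numerically trivial
line bundles. By \eqref{eq:KV} there are $f_\alpha\colon\cQ\to\cJ_N$ with
$f_{\alpha\beta}\equiv f_\alpha-f_\beta$ modulo $\cJ'_N$.

The maps $Ef_\alpha$ glue modulo $\cJ'_N$, and the maps
$\lambda_\alpha-\Lambda f_\alpha$ glue modulo $\Lambda\cJ'_N$. By the
vanishing of $H^0$ in \eqref{eq:KV}, both take rational values. Evaluating
at $v_0$, we can write any element of $V$ as $A+\Lambda\varphi$, where
$\delta^N\varphi$ is a formal function, and $A$ and $E\varphi$ are
rational.

The action of $E$ on rational tensors is semisimple. After subtracting a
rational function from $\varphi$, we may thus assume that $c=E\varphi$
has degree zero. Then $\varphi=f+c\log t$ with $f\in\cK_N$. Since
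$A+\Lambda\varphi$ has degree zero, $\Lie_EA=-\Lambda c$, and so
$\Lie_E^2A=0$. By semisimplicity, $\Lie_EA=\Lambda c=0$.
\end{proof}

\section{Formal symmetries}\label{se:symmetries}

We now shrink $P$ until the elements of $\fg$ admit generalized
Hamiltonians that form a Lie algebra.

Let $\cC$ be the space of Casimirs in $\cK_2$, and $\cC_1=\cC\cap\cK_1$.
By \eqref{eq:basic}, the elements of $\cC$ and the tensors $a\wedge\Pi^r$,
for $a\in\fg$, are killed by $Z$ and by all formal Hamiltonian fields.
They are rational by Proposition~\ref{pr:invariants}. For such a tensor
$T$, the differential operator $f\mapsto\Lie_{H_f}T$ vanishes formally at
$v_0$, hence identically. So $T$ is killed by all elementary fields. We
apply Lemma~\ref{le:reduction} to the maps $e\mapsto eT$. (Here and below
we use a countable family with dense span.) After this first reduction,
\begin{equation}\label{eq:P2}
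e(c)=c\quad(c\in\cC),\qquad \fg\,\cC=0,\qquad
[\fg,\fg]\subset\ft:=\{a\in\fg;\ a\wedge\Pi^r=0\}.
\end{equation}
Set
$$
\cK^+=\cK_1\oplus\cC_1\log t,\qquad \fl=\fg+H(\cK^+),
$$
and let $\fa$ be the space of rational elements of $\fl$. These spaces do
not depend on $t$. Every $A\in\fl$ is a Poisson vector field with
$A\,\cC=0$, $A\,\cK^+\subset\cK_2$ and $\dv A\in\cK_1$.

\begin{lemma}\label{le:rational}
One has $\fl=\fa+H(\cK^+)$. The kernel of $H$ on $\cK^+$ is $\cC_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:P2} and Lemma~\ref{le:delta}(b), we have
$[\ft,[\ft,\fg]]\subset H(\cK_1)$. So the ideal $\ft\cap\fg_0$ kills the
irreducible $G^\circ$-subquotients of $\fg/(\fg\cap H(\cK_1))$. Since
$\fg/\ft$ is abelian, these subquotients are characters that extend to
$\fg$. The first assertion follows from Proposition~\ref{pr:lifting}.

Suppose that $\varphi=f+c\log t$ is a Casimir. For local sections $e$ of
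$P_W$, consider the sections $e^{-1}f+c\log e^{-1}t$ of $\cJ_1$, with the
logarithm normalized to vanish at the center of expansion. Their
differences are Casimirs of degree zero, hence lie in $\cJ'_1$. By
\eqref{eq:glue}, $\varphi$ is rational. As $E\varphi=c$ and $Ec=0$, we get
$c=0$.
\end{proof}

The lemma remains true when $P$ is shrunk further and $\fl$, $\fa$ are
redefined accordingly.

Let $A\in\fa$. By \eqref{eq:regular}, $\delta A$ and $\delta\dv A$ are
regular on $M$. By \eqref{eq:basic}, the map $e\mapsto e(A)$ modulo
$H(\cK_1)$ is therefore killed by the lifted elementary fields. After a
second reduction, we have
\begin{equation}\label{eq:P3}
e(A)=A+H_{u_A(e)}\ \text{ with } u_A(e)\in\cK_1,\qquad
[\fg,\fl]\subset H(\cK_1).
\end{equation}
It follows that $[\fl,\fl]\subset H(\cK_2)$. For $A,B\in\fl$, write
$[A,B]=H_{F_{AB}}$, where $F\colon\fl\times\fl\to\cK_2$ is continuous,
bilinear and alternating.

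\begin{lemma}\label{le:jacobi}
After a third reduction, one has
$$
AF_{BC}+BF_{CA}+CF_{AB}=0\qquad(A,B,C\in\fa).
$$
\end{lemma}

\begin{proof}
Fix $A,B\in\fa$, and for $b\in\fl$ put
$\ell(b)=bF_{AB}-AF_{bB}+BF_{bA}$. This is unchanged if one adds
Casimirs to the values of $F$. For $b=H_\varphi$ with $\varphi\in\cK^+$,
we may take $F_{bA}=-A\varphi$ and $F_{bB}=-B\varphi$, so that
$$
\ell(H_\varphi)=\{\varphi,F_{AB}\}+[A,B]\varphi=0.
$$
In the same way, \eqref{eq:basic} gives
$\ell(Z)=\dv[A,B]-A\dv B+B\dv A=0$.

For $e\in P$, put
$$
\Psi(e)=F_{AB}+Au_B(e)-Bu_A(e)+\{u_A(e),u_B(e)\}\in\cK_2.
$$
Its Hamiltonian field is $e[A,B]$. For local sections $e$ of $P_W$, the
functions $e^{-1}\Psi(e)$ thus differ by Casimirs. By \eqref{eq:glue},
$F_{AB}$ is rational. So we can define a morphism
$$
\kappa\colon P\to\cC,\qquad \kappa(e)=e(F_{AB})-\Psi(e).
$$
For $g\in G$ we have $u_A(ge)=u_A(g)+gu_A(e)$ modulo $\cC$. Apply $g$ to
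the equality $e(F_{AB})=\Psi(e)+\kappa(e)$, and expand using
$g(A)=A+H_{u_A(g)}$ and $g(B)=B+H_{u_B(g)}$. This gives
$\kappa(ge)=\kappa(g)+\kappa(e)$. The same computation, for the first
order automorphism defined by an element of $\fg$, gives
$d\kappa=\ell(\omega)$.

So $\kappa$ is equivariant for an action of $G$ by translations. It is
killed by the lifted elementary fields, since a frame sends $H_{\log f}$
into $H(\cK^+)$ and sends $Z$ into $Z+\fh$. We apply
Lemma~\ref{le:reduction} to the maps $\kappa$, for $A,B$ in a countable
family with dense span. Then $\ell$ vanishes on the new $\fg$, and hence
on the new $\fl$.
\end{proof}

From now on $P$ is fixed. Let $\fa_0$ be a closed complement of
$\fa\cap H(\cK^+)$ in $\fa$, and write $p_A$ for the element of a second
copy of $\fa_0$ that corresponds to $A$. On
$$
\fL=\Bigl(\bigcup_N\cK_N\Bigr)\oplus\cC_1\log t\oplus\{p_A;\ A\in\fa_0\},
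$$
extend the Poisson bracket by $[p_A,f]=Af$ and $[p_A,p_B]=F_{AB}$. By
Lemma~\ref{le:jacobi} this is a Lie algebra, and $\cC$ is central in it.
The map $\rho(f+p_A)=H_f+A$ is a morphism of Lie algebras. Let $\fL_1$ be
the subspace of $\fL$ in which the first component belongs to
$\cK_1+\cC$. By Lemma~\ref{le:rational}, the sequence
$$
0\to\cC\to\fL_1\xrightarrow{\ \rho\ }\fl\to0
$$
is exact. Choose a continuous linear section $b\mapsto\tilde b$. By
\eqref{eq:P3}, $[\tilde b,\fL_1]\subset\fL_1$ for $b\in\fg$.

Fix a continuous linear form $\eps$ on $\cC$ such that $\eps(1)=1$ and
$\eps(\cC\cap I)=0$. We obtain a $2$-cocycle $\Omega_0$ on $\fg$ and, by
\eqref{eq:P3}, a character $\theta$ of $\fg$:
$$
\Omega_0(a,b)=\eps\bigl([\tilde a,\tilde b]-\widetilde{[a,b]}\bigr),
\qquad
\theta(A+H_{f+c\log t})=\eps(c)\quad(A\in\fa_0).
$$

\section{The moment map}\label{se:moment}

The aim of this section is to construct a global Poisson vector field
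that coincides with $E$ on $Y$ and has trace zero at the origin.

Let $K'\subset K$ be the common kernel of the characters of $K$ whose
line bundles on $W$ are topologically trivial. It contains $[K,K]$, and
$P_K$ has a reduction $P_{K'}$ to $K'$. A character $\chi$ of $\fk$
vanishes on the Lie algebra $\fk'$ if and only if $c(\chi)=0$. By
averaging over $K'$ one deduces:
\begin{equation}\label{eq:noflat}
\parbox{0.8\textwidth}{if a closed $1$-form on $P_{K'}$ takes a constant
value on each fundamental vector field, then these values are zero.}
\end{equation}
In particular, all characters of $\fg$ vanish on $\fk'$. By \eqref{eq:P3},
each $z\in\fk'_\C$ is thus of the form $H_{\mu_z}$ with $\mu_z\in\cK_1$.
Put $\fz'=\fz\cap\fk'_\C$. For $z\in\fz'$ we choose $\mu_z$ invariant
under $K$. We also choose $t$ to be an eigenvector of $K$.

\begin{lemma}\label{le:period}
If $z\in\fz'$, and $b\in\fg$ is $K$-invariant, then $b\mu_z\in\cC$ and
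$$
\eps(b\mu_z)=-\chi_0(z)\,\theta(b).
$$
\end{lemma}

\begin{proof}
The function $b\mu_z$ is a Casimir because $[b,z]=0$. Write
$b=A+H_{f+c\log t}$ with $A\in\fa_0$. Averaging over $K$ gives
$b=\bar A+H_{\bar f}+cH_{\log t}$, with $\bar A$ and $\bar f$ invariant.
We have $H_{\bar f}\,\mu_z=-z\bar f=0$ and
$H_{\log t}\,\mu_z=-\chi_0(z)$. It remains to prove that
$\eps(\bar A\mu_z)=0$.

By \eqref{eq:P3} we can write $e(A)=\bar A+H_{u(e)}$, where
$u\colon P_{K'}\to\cK_1$ is equivariant. Lift $\bar A$ to $p\in\fL_1$,
and put $\nu=p+u$. By \eqref{eq:MC}, the $1$-form
$\psi=d\nu-[\tilde\omega,\nu]$ takes its values in $\cC$. For tangent
vectors $X,X'$, set $a=\tilde\omega(X)$ and $a'=\tilde\omega(X')$. Since
$\cC$ is central,
$$
d\psi(X,X')=-[[a,a'],\nu]+[a,[a',\nu]]-[a',[a,\nu]]=0 .
$$
On the fundamental field of any $z\in\fk'$, the value of $\psi$ is
$zu-[\mu_z,p+u]=\bar A\mu_z$, which is constant. We apply
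\eqref{eq:noflat} to $\eps(\psi)$.
\end{proof}

\begin{proposition}\label{pr:exact}
On $P_{K'}$ one has $\theta(\omega)=d\phi$ for a $C^\infty$ function
$\phi$ on $W$.
\end{proposition}

\begin{proof}
Since $\theta$ is a character and vanishes on $\fk'$, the form
$\theta(\omega)$ comes from a closed form on $W$. Denote its class by
$[\theta]$.

Let $\Omega$ be the average of $\Omega_0$ over $K$. For $z\in\fk'$, the
cocycle identity shows that $\Omega(z,\cdot)$ is a character of $\fg$. It
is thus determined by its values on $K$-invariant elements $b$. Let
$\bar z\in\fz'$ be the average of $z$. For such $b$, Lemma~\ref{le:period}
gives
$$
\Omega(z,b)=\Omega_0(\bar z,b)=-\eps(b\mu_{\bar z})=\chi_0(z)\theta(b).
$$
Hence $\Omega(z,\cdot)=\chi_0(z)\theta$.

Let $\beta$ be the closed invariant $2$-form on $P_{K'}$ given by
$\beta(X,X')=\Omega(\omega(X),\omega(X'))$. Let $\alpha$ be the composite
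of a connection form with $\chi_0$. Then $\beta-\alpha\wedge\theta(\omega)$
is basic, and its differential is $-d\alpha\wedge\theta(\omega)$. Therefore
$$
h\cup[\theta]=0\quad\text{in }H^3(W;\C).
$$
Write $[\theta]=[\gamma_1]+[\overline\gamma_2]$, with $\gamma_1,\gamma_2$
holomorphic $1$-forms. Comparing Hodge types gives $h\cup[\gamma_i]=0$.
Since $w\ge2$, it follows that
$\int_W\gamma_i\wedge\overline\gamma_i\wedge h^{w-1}=0$. The class $h$ is
represented by a semipositive form that is positive on a non-empty open
set. So $\gamma_1=\gamma_2=0$.
\end{proof}

\begin{lemma}\label{le:s}
There is $s\in\fz'$ such that $\chi_0(s)=1$, $[s,\fg]\subset\fh$, and $s$
acts on $\cO/I$ as $E$.
\end{lemma}

\begin{proof}
Let $\mathrm{pr}\colon\fg_0\to\fz$ be the projection given by the Levi
decomposition. Suppose that $\chi_0$ vanishes on
$\mathrm{pr}(\fh_0)\cap\fz'$. Then some linear form $\chi$ on $\fz$
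agrees with $\chi_0$ on $\fz'$ and vanishes on $\mathrm{pr}(\fh_0)$. We
get $c(\chi)=h$, and $h^w=0$ by Lemma~\ref{le:bott}, which is absurd.

So there is $a\in\fh_0$ with $s=\mathrm{pr}(a)\in\fz'$ and $\chi_0(s)=1$.
After averaging $a$ over $K$, the element $a-s$ is pro-nilpotent and
commutes with $s$. Thus $s$ is the semisimple part of $a$. Since $a$ acts
by zero on $\fg/\fh$, so does $s$.

Consider the symplectic space $T=(\fg_0+\fh)/\fg_0$. The map
$\fg_0\to\mathfrak{sp}(T)$ is onto, as quadratic Hamiltonians show.
Hence $\fk_\C\to\mathfrak{sp}(T)$ is onto, and the central element $s$
acts by zero on $T$. It also acts by zero on $\fg/(\fg_0+\fh)$. Being
semisimple, it acts by zero on the tangent space to $U$, and therefore on
$\cO(0)/I$. Finally, $st=t$.
\end{proof}

\begin{proposition}\label{pr:field}
There is a Poisson vector field $A$ of degree zero on $M$ such that
\begin{enumerate}
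\item $A$ is tangent to $Y$, and coincides with $E$ on $Y$;
\item $A$ vanishes at the origin, and its linear part has trace zero;
\item the linear part of $A$ is nilpotent on the tangent space to
$\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $s$ as in Lemma~\ref{le:s}, and put $\mu=\mu_s$. A Casimir in
$\cO(0)$ is killed by $\fg$, hence is constant on $Y$. So $\eps$ and the
quotient map combine into a $\fg$-equivariant map
$$
\eps\colon\cO(0)+\cC\to\cO(0)/I .
$$

Since $s$ is semisimple and $[s,\fg]\subset\fh$, any $b\in\fg$ is a sum
$b_0+H_f$, with $[s,b_0]=0$ and $f\in\cO(0)$. Then $b_0\mu\in\cC$ and
$H_f\mu=-sf\in I$. So $\eps(b\mu)$ is a constant, which depends on $b$ in
a $K$-invariant way. By Lemma~\ref{le:period},
\begin{equation}\label{eq:bmu}
b\mu\in\cO(0)+\cC,\qquad \eps(b\mu)=-\theta(b)\qquad(b\in\fg).
\end{equation}

Apply Proposition~\ref{pr:lifting} to $V=\C\mu+\cO(0)+\cC$ and to the
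inclusion $\cK_0\subset\cK_2$. The irreducible subquotients of $V/\cO(0)$
are trivial. We get a rational function $\tau$ of degree zero with
$\mu-\tau\in\cO(0)$.

Let $\Phi(e)$ be the class of $\mu-e\tau$ in $\cK_2/(\cO(0)+\cC)$. This
holomorphic map on $P_W$ satisfies $d\Phi=\omega\Phi$ and vanishes at
$e_0$. All its derivatives vanish there, so it is zero. We can thus
define on $P_{K'}$ the equivariant map
$$
F(e)=\eps(\mu-e\tau)-\phi\ \in\cO(0)/I .
$$
By \eqref{eq:bmu} and Proposition~\ref{pr:exact},
$$
dF=-\eps(\omega\, e\tau)-\theta(\omega)
=\omega F-\eps(\omega\mu)-\theta(\omega)=\omega F .
$$
Extend $F$ equivariantly to $P_W$ and apply Lemma~\ref{le:flat}. After
adding an element of $\C[[y]]$ to $\tau$, we get $\eps(\mu-e\tau)=0$ for
a frame $e\in P_{K'}$ at $v_0$. Put $A=H_\tau$. Then
\begin{equation}\label{eq:A}
e(A)=s-H_f\quad\text{for some } f\in I\cap\cO(0).
\end{equation}
In particular $A$ is regular at $v_0$, hence on $M$ by
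\eqref{eq:regular}. As $H_f$ vanishes on $Y$, Lemma~\ref{le:s} gives (a).
The origin lies in $Y$, so $A$ vanishes there.

The map $z\mapsto(\dv z)(v_0)$ is a character of $\fg_0$. It is unchanged
if the volume form is multiplied by a unit of $\cO(0)$. Its line bundle
is trivialized by $dy\wedge dx$, so it vanishes on $s\in\fz'$. Moreover,
$\dv H_g=Zg$ vanishes on $Y$ when $g$ does. By \eqref{eq:A},
$(\dv A)(v_0)=0$. Since $\dv A\in\C[[y]]$, it vanishes at the origin. This
proves (b).

Finally, $e(A)\in\fg$, so $A$ preserves the $\overline\nabla_i$ by
\eqref{eq:P1}. Put $\fq=\fp\cap\C[[y]]$. By (a), $A$ maps $\C[[y]]$ into
$\fq$. For $g\in\fq$ we thus have
$$
\nabla_i(Ag)\equiv A(\nabla_ig)\equiv0\pmod{\fp}.
$$
Evaluating at the origin gives $Ag\in(y)^2$. So the square of $A$ is zero
on $(y)/(y)^2$, which proves (c).
\end{proof}

\section{Statement of the result}

We now drop the assumption \eqref{eq:bad}.

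\begin{theorem}\label{th:main}
Let $\Pi$ be a graded Poisson structure on
$M=\Spec\C[[y_1,\dots,y_\sigma]][x_1,\dots,x_n]$. If
$\{x=0\}\subset D_{2j}\ne M$, then $\dim D_{2j}\ge2j$.
\end{theorem}

\begin{proof}
We argue by induction on $n$, for all $\sigma$ at once. For $n=0$ the
hypothesis is never satisfied. Suppose that $\Pi$ is a counterexample.
Then \eqref{eq:bad} holds. We replace $\Pi$ as in Lemma~\ref{le:general},
and take $A$ as in Proposition~\ref{pr:field}.

The graded Poisson automorphisms of $S$ form a pro-algebraic group whose
Lie algebra contains $A$. Let $\mathbb T$ be the smallest torus whose Lie
algebra contains $E$ and the semisimple part $A_s$ of $A$. By
Proposition~\ref{pr:field}(c), $\mathbb T$ acts trivially on $\C[[y]]$. By
(a), and since $Y\not\subset\Sigma$, we have $A_s\ne0$. By (b), $A_s$ is
then not proportional to $E$. So $\mathbb T$ has dimension at least two.

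We may choose the $x_i$ to be eigenvectors of $\mathbb T$. Take a
cocharacter not proportional to $E$, subtract a suitable rational
multiple of $E$, and clear denominators. This gives a second grading of
$S$ for which $\Pi$ has degree zero, and a partition $x=(x',x'')$ into two
non-empty sets. For this grading $y$ and $x'$ have degree zero, and the
variables $x''$ have positive degrees. In particular, $\Pi$ is tangent to
$\Sigma'=\{x''=0\}$.

If $\Sigma'\not\subset D_{2j}$, we apply the induction hypothesis to
$\Sigma'=\Spec\C[[y]][x']$, with the first grading. Its degeneracy locus
is $D_{2j}\cap\Sigma'$.

If $\Sigma'\subset D_{2j}$, we apply it to $\Spec\C[[y,x']][x'']$, with
the second grading. Its degeneracy locus has the same completion at the
origin as $D_{2j}$, hence the same dimension.

In both cases $\dim D_{2j}\ge2j$, a contradiction.
\end{proof}

\section{Application: Bondal's conjecture for projective spaces}

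By a theorem of Bondal and Polishchuk (\cite{Bon}, \cite[\S12]{Po}), every
Poisson structure $\pi$ on $\PP^N$ is the image of a Poisson structure
$\Pi$ on $\C^{N+1}$ with homogeneous quadratic coefficients. Such a $\Pi$
is a graded Poisson structure, with $\sigma=0$ and all $d_i=1$. The
passage from $\Pi$ to $\pi$ below is the argument of \cite{Po} and
\cite[Lemma 16]{GP}.

\begin{theorem}\label{th:bondal}
Let $\pi$ be a holomorphic Poisson structure on $\PP^N$, and let
$0\le2k<N$. Then $D_{2k}(\pi)$ has an irreducible component of dimension
at least $2k+1$.
\end{theorem}

\begin{proof}
The cone $D_{2k+2}(\Pi)$ has dimension at least $2k+2$. This is clear if
it is equal to $\C^{N+1}$. Otherwise it follows from
Theorem~\ref{th:main}, since $\Pi$ vanishes at the origin. Its
projectivization $X$ thus has dimension at least $2k+1$.

Suppose that $D_{2k}(\pi)$ is empty or has dimension at most $2k$. Then
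$X\setminus D_{2k}(\pi)$ is not empty. Among its non-empty closed
irreducible subvarieties whose cones are tangent to $\Pi$, choose one,
$X'$, of minimal dimension. It is smooth, since $\Pi$ is also tangent to
the cone over its singular locus.

The rank of $\pi$ never exceeds that of $\Pi$. So both ranks are equal to
$2k+2$ over $X'$. The symplectic leaves of $\pi$ form a regular foliation
of $X'$, of some codimension $q$, and the leaves of $\Pi$ project onto
them by local isomorphisms. They define a flat holomorphic connection on
$\cO_{\PP^N}(-1)|_{X'}$ along this foliation. By Bott's vanishing theorem
\cite{Bott}, the $(q+1)$-th power of the hyperplane class is zero in
$H^{2q+2}(X';\C)$.

A general linear subspace of codimension $2k+1$ does not meet
$D_{2k}(\pi)$. Its intersection with $X'$ is therefore a non-empty
projective manifold of dimension $q+1$. On it the $(q+1)$-th power of the
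hyperplane class is not zero, a contradiction.
\end{proof}

\end{document}
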